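\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Tameness of Subriemannian Spheres in Carnot Groups of Step 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The unit sphere of a Carnot group of step 3 need not belong to any o-minimal structure. This happens in dimension 7, and in every free Carnot group of rank and step at least 3. We also give a necessary and a sufficient algebraic condition for a sphere of step 3 to be subanalytic. The two agree, for instance, when the third layer is a line. The proofs rest on the second variation of the end-point mapping, the Goh condition, and a quantitative reduction to subgroups.
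\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the tameness problem for subriemannian spheres. The problem asks for a class of sets, with the finiteness properties of semialgebraic sets, that contains the spheres of real-analytic subriemannian structures. We show that no such class exists, already for Carnot groups of step 3. We also determine when a sphere of step 3 is subanalytic, apart from a degenerate case described below.

We begin with the objects involved; see \cite{Mo} and \cite{DM} for background. A Carnot group $\G$ of step $r$ is a simply connected Lie group whose Lie algebra is graded,
\begin{equation}\label{graded}
\mathfrak g=V^1\oplus\cdots\oplus V^r,\qquad [V^1,V^i]=V^{i+1},\qquad V^{r+1}=0,
\end{equation}
with an inner product on $V^1$. Its rank is $k=\dim V^1$. Curves tangent to the left translates of $V^1$ are called horizontal, and $d(q)$ denotes the least length of a horizontal curve from the unit to $q$. In exponential coordinates the unit sphere $S=\{d=1\}$ is a compact subset of $\R^n$. A \emph{structure} is a collection of subsets of the spaces $\R^m$ that contains the semialgebraic sets and is stable under Boolean operations, products and linear projections. Its members are called \emph{definable}. It is \emph{o-minimal} if every definable subset of $\R$ has finitely many components. The globally subanalytic, exp-log and Pfaffian sets all lie in o-minimal structures.

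An analytic subriemannian distance is subanalytic off the diagonal when no minimizer satisfies the Goh condition. This comes from the work of Agrachev--Sarychev \cite{AS}, Jacquet \cite{Ja} and Agrachev--Gauthier \cite{AG}, and it covers all Carnot groups of step 2. Agrachev, Bonnard, Chyba and Kupka \cite{ABCK} found that the flat Martinet sphere is not subanalytic, because of an exponentially small term. In \cite{AG} this was carried over to Carnot groups that project onto the Martinet space, among them the free groups of step at least 3. Borza and Rizzi \cite{BR} gave an algebraic test for such a projection. They also listed groups that have Goh--Legendre geodesics and fail the test. The loss of subanalyticity led to a search for a larger category. Martinet spheres were studied from the exp-log point of view in \cite{BLT,BT}, and a section of the Engel sphere in \cite{SP}. The nonsmooth minimizer of \cite{CJ} is a semialgebraic curve, so it does not obstruct tameness. As far as we know, it has remained open whether every analytic subriemannian sphere lies in some o-minimal structure.

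Our results are expressed through the \emph{Legendre forms}
\begin{equation}\label{legendre}
M_{\lambda,y}(a,b)=\lambda[a,[b,y]],\qquad \lambda\in(V^3)^\star,\quad y,a,b\in V^1 .
\end{equation}
Let $\M$ be the cone of all these forms, and let $\Pos$ be the cone of symmetric positive semidefinite forms on $V^1$. The form $M_{\lambda,y}$ is symmetric exactly when the line through $y$ satisfies the Goh condition for $\lambda$. It lies in $\Pos$ when the Legendre condition holds too. We prove three statements.
\begin{itemize}
\item If some $M\in\M\cap\Pos$ has $[\ker M,V^1]\neq V^2$, then the sine function and the integers are definable from $S$. Hence $S$ lies in no o-minimal structure (Theorem \ref{wild}).
\item If $\M\cap\Pos\neq\{0\}$, then the exponential function is definable from $S$, and $S$ is not subanalytic (Theorem \ref{exp}).
\item If $r\le3$ and $\overline{\M}\cap\Pos=\{0\}$, then $S$ is subanalytic (Theorem \ref{sub}).
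\end{itemize}
The first statement settles the tameness problem in the smallest possible step. It applies to all free groups of rank and step at least 3, and it passes to generic distributions of rank at least 3 in high dimension (Corollary \ref{free}). The other two give a necessary and sufficient condition whenever $\M$ is closed (Corollary \ref{iff}). The second needs no Martinet quotient, and the third allows minimizers that satisfy both the Goh and the Legendre condition. We do not decide subanalyticity when $\M\cap\Pos=\{0\}$ but $\overline{\M}\cap\Pos\ne\{0\}$.

The method comes from the work of Tan and Yang \cite{TY} on smoothness of geodesics; see also \cite[Section 6]{LM}. They wrote the end-point mapping in terms of the first layer of a curve and computed its Hessian in step 3. They then observed that the Goh condition confines a singular minimizer to a subgroup of lower rank. Here the Hessian is used in two ways. First, along a Goh line it can be recovered from the sphere by definable operations, and so can its Jacobi fields, which may oscillate. Second, it gives an inequality that forces a minimizer with a large multiplier to stay close to a chain of subgroups. An induction along this chain replaces the reduction of \cite{TY}. We also use a classical Riccati argument \cite[Chapter XI]{Ha} and Bautin's division of an analytic family by its coefficients \cite{FY}. The passage from a manifold to its tangent group follows \cite{AG}.

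Section 2 fixes notation and describes the end-point mapping. Section 3 contains the second variation. In Section 4 we prove the definability of Jacobi fields and carry out the reduction to subgroups. The main theorems are in Section 5.

\section{The Distance and the End-Point Mapping}

\subsection{Carnot Groups and Definability}
A map is definable if its graph is. Every set described by a first-order formula in definable sets is definable. In particular, infima over definable sets, pointwise limits and derivatives of definable functions are definable. Compact subanalytic sets belong to the o-minimal structure $\R_{an}$, in which every definable function on a half-line grows at most polynomially \cite{DM}.

From now on \emph{definable} refers to the smallest structure containing $S$. The dilations $\delta_s$, equal to $s^i$ on $V^i$, are polynomial and satisfy $d\circ\delta_s=sd$ for $s>0$. Hence $d$ is definable.

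We write $V=V^1$. Bilinear forms on $V$ are identified with operators by $M(a,b)=\la a,Mb\ra$, and $|M|$ is the Hilbert--Schmidt norm.

\begin{example}\label{ex}
Let $Q\ne0$ be a symmetric bilinear form on a vector space $U$. Put $V^1=U\oplus\R e$, $V^2=\Lambda^2V^1$ and $V^3=\R$. For $a,b\in V^1$ and $u,u'\in U$ set
$$[a,b]=a\wedge b,\qquad [u,u'\wedge e]=Q(u,u'),\qquad [U,\Lambda^2U]=[e,V^2]=0 .$$
The Jacobi identity amounts to the symmetry of $Q$. We obtain a Carnot group $\G_Q$ of step 3, which has dimension 7 when $\dim U=2$. For $\lambda=1$ and $y=u+ce$, we have $\lambda[y,V^2]=0$ exactly when $u\in\ker Q$. In that case $M_{\lambda,y}=cQ$, extended by zero on $e$.
\end{example}

\subsection{The End-Point Mapping in the First Three Layers}
A horizontal curve from the unit is determined by its first layer $x\in H^1([0,T],V)$, $x(0)=0$, and has the same length as $x$. By the formulas of \cite[Sections 2 and 3]{TY}, the next two exponential coordinates $q^2,q^3$ of the curve satisfy
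$$\dot q^2=\tfrac12[x,\dot x],\qquad \dot q^3=\tfrac12\tfrac{d}{dt}[q^2,x]+\tfrac13[x,[x,\dot x]].$$
We replace the coordinate $q^3$ by $q^3-\frac12[q^2,q^1]$. This change is polynomial, with polynomial inverse, so it affects neither definability nor subanalyticity. The end-point mapping becomes
\begin{equation}\label{end}
\E(x)=\Big(x(T),\ \frac12\int_0^T[x,\dot x]\,dt,\ \frac13\int_0^T[x,[x,\dot x]]\,dt,\ \dots\Big),
\end{equation}
where the dots stand for the higher layers, if any. Moreover
\begin{equation}\label{energy}
\frac{d(q)^2}{T}=\min\Big\{\int_0^T|\dot x|^2dt:\ x(0)=0,\ \E(x)=q\Big\}.
\end{equation}

A \emph{multiplier} is a pair $\mu\in(V^2)^\star$, $\lambda\in(V^3)^\star$. It defines a one-form on $V$,
$$\omega_x(v)=\tfrac12\mu[x,v]+\tfrac13\lambda[x,[x,v]],$$
and $\int_x\omega=\mu\E^2(x)+\lambda\E^3(x)$ when $x(0)=0$. By the Jacobi identity the differential of $\omega$ at $x$ is the skew form
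\begin{equation}\label{B}
B_x(a,b)=\mu[a,b]+\lambda[x,[a,b]].
\end{equation}

\begin{lemma}\label{poly}
For each multiplier there is a polynomial $P$ such that
$\int_x\omega=P\big(x(0),\E(x-x(0))\big)$ for all $x\in H^1([0,T],V)$.
\end{lemma}
\proof Fix $c\in V$. By (\ref{B}), the one-forms $\omega_{c+z}$ and $\omega_z+\frac12\lambda[c,[z,dz]]$ in the variable $z$ have the same differential. So they differ by $d_zp$, where $p(c,z)$ is a polynomial. Integrating along $z=x-c$ with $c=x(0)$ gives
$$\int_x\omega=\mu\E^2(z)+\lambda\E^3(z)+\lambda[c,\E^2(z)]+p(c,\E^1(z))-p(c,0).$$
\endproof

\section{The Second Variation of the End-Point Mapping}

\subsection{The Index Form}
Fix a multiplier and write $M_v=M_{\lambda,v}$, which is linear in $v$. The Jacobi identity gives $\lambda[v,[a,b]]=M_v(b,a)-M_v(a,b)$. Together with the definition (\ref{legendre}) this yields
\begin{equation}\label{identities}
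B_x=B_0+M_x^\top-M_x,\qquad (M_a^\top-M_a)\,b=M_b^\top a .
\end{equation}
In particular $M_y$ is symmetric if and only if $\lambda[y,V^2]=0$, which is the Goh condition of \cite{TY} for the line $ty$. Note also that $M_yy=0$.

For curves on $[t_1,t_2]$ we have
\begin{equation}\label{first}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\int_{x+\epsilon\phi}\omega=\Big[\omega_x(\phi)\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}B_x(\phi,\dot x)\,dt .
\end{equation}
Hence the critical points of the action $\mathcal A(x)=\int|\dot x|^2dt+2\int_x\omega$, with fixed ends, are the solutions of
\begin{equation}\label{normal}
\ddot x=B_x\dot x .
\end{equation}
We call them \emph{normal extremals}. They have constant speed, because $B_x$ is skew. Differentiating (\ref{first}) once more, we find that the second derivative of $\mathcal A$ in a direction $\phi\in H^1_0$ is $2I(\phi)$, where
\begin{equation}\label{index}
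I(\phi)=\int_{t_1}^{t_2}\Big(|\dot\phi|^2+\la\phi,B_x\dot\phi\ra+\la\phi,M_{\dot x}\phi\ra\Big)dt .
\end{equation}

\subsection{Jacobi Fields}
We use (\ref{index}) for all $\phi\in H^1$. By (\ref{identities}) and an integration by parts, the associated symmetric bilinear form is, for smooth $\psi$,
\begin{equation}\label{green}
I(\phi,\psi)=\Big[\la\phi,\dot\psi-\tfrac12B_x\psi\ra\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\la\phi,-\ddot\psi+B_x\dot\psi+M_{\dot x}^\top\psi\ra\,dt .
\end{equation}
A \emph{Jacobi field} is a solution of $\ddot\psi=B_x\dot\psi+M_{\dot x}^\top\psi$. Let $Y$ be the matrix solution with $Y(t_1)=0$ and $\dot Y(t_1)={\rm Id}$.

\begin{lemma}\label{riccati}
Let $x$ be a normal extremal such that $I\ge0$ on $H^1_0([t_1,t_2],V)$. Then $Y$ is invertible on $(t_1,t_2)$, and there $R=\dot YY^{-1}$ satisfies
\begin{equation}\label{ric}
R-R^\top=B_x,\qquad \dot R=M_{\dot x}^\top-R^\top R .
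\end{equation}
\end{lemma}
\proof Suppose that a Jacobi field vanishes at $t_1$ and at some $t\in(t_1,t_2)$. Restrict it to $[t_1,t]$ and extend it by zero. By (\ref{green}) the resulting curve has $I=0$, so it minimizes $I$ and is a Jacobi field on $[t_1,t_2]$. It vanishes on an interval, hence everywhere. Thus $Y(t)$ is invertible.

Now apply (\ref{green}) on $[t_1,t]$ to two Jacobi fields vanishing at $t_1$. The symmetry of $I$ shows that $R-\frac12B_x$ is symmetric, which is the first identity. Then $\dot R=B_xR+M_{\dot x}^\top-R^2=M_{\dot x}^\top-R^\top R$.
\endproof

\section{Goh Lines and the Reduction to Subgroups}

\subsection{Jacobi Fields of a Goh Line}
In this subsection the step is arbitrary. Let $y\in V$ and a multiplier satisfy
\begin{equation}\label{gohline}
\lambda[y,V^2]=0,\qquad \mu[y,V]=0 .
\end{equation}
Then $ty$ is a normal extremal. Along it the forms $B=B_0$ and $M=M_y$ are constant, and $M$ is symmetric.

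\begin{prop}\label{transfer}
Assume (\ref{gohline}), and assume that the index form of the line $ty$ is nonnegative on $H^1_0([0,T],V)$ for every $T>0$. Then every solution of $\ddot\psi=B\dot\psi+M\psi$ is definable on $(0,\infty)$.
\end{prop}
\proof (1) We first show that
$$\Phi(T,a,b)=\inf\{I(\psi):\ \psi\in H^1([0,T],V),\ \psi(0)=a,\ \psi(T)=b\}$$
is definable. For $\epsilon>0$ and $\rho>|b-a|^2/T$, let $\mathcal C$ be the set of curves $x=ty+\epsilon\psi$ with $\psi(0)=a$, $\psi(T)=b$ and $\int|\dot\psi|^2\le\rho$. For these boundary values,
\begin{equation}\label{en}
\int_0^T|\dot x|^2dt=T|y|^2+2\epsilon\la y,b-a\ra+\epsilon^2\int_0^T|\dot\psi|^2dt .
\end{equation}
So $\mathcal C$ consists of the curves from $\epsilon a$ to $Ty+\epsilon b$ with $\int|\dot x|^2\le L$, where $L=T|y|^2+2\epsilon\la y,b-a\ra+\epsilon^2\rho$. By (\ref{energy}) and Lemma \ref{poly},
$$\inf_{\mathcal C}\mathcal A=\inf\Big\{\frac{d(q)^2}{T}+2P(\epsilon a,q):\ q^1=Ty+\epsilon(b-a),\ \frac{d(q)^2}{T}\le L\Big\}.$$
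This is a definable function of $(T,a,b,\rho,\epsilon)$.

On the other hand, (\ref{gohline}) gives
$$B_x(\psi,\dot x)=\epsilon\big(\la\psi,B\dot\psi\ra+\la\psi,M\psi\ra\big)+\epsilon^2\lambda[\psi,[\psi,\dot\psi]] .$$
Integrating (\ref{first}) in $\epsilon$ and adding (\ref{en}), we get
$$\mathcal A(x)=p(T,a,b,\epsilon)+\epsilon^2I(\psi)+\tfrac23\epsilon^3\int_0^T\lambda[\psi,[\psi,\dot\psi]]\,dt ,$$
where $p$ is a polynomial that collects the boundary terms. For fixed $T,a,b,\rho$ the last integral is bounded uniformly in $\psi$. Therefore
$$\Phi=\lim_{\rho\to\infty}\ \lim_{\epsilon\to0}\ \epsilon^{-2}\big(\inf_{\mathcal C}\mathcal A-p\big),$$
and $\Phi$ is definable.

(2) By Lemma \ref{riccati}, $Y(T)$ is invertible for every $T>0$. So there is a unique Jacobi field $\psi_{a,b}$ with values $a$ at $0$ and $b$ at $T$. By (\ref{green}), $I(\psi_{a,b}+\phi)=I(\psi_{a,b})+I(\phi)$ for $\phi\in H^1_0$. Hence $\Phi(T,a,b)=I(\psi_{a,b})$. Since $\psi_{0,b}(t)=Y(t)Y(T)^{-1}b$, formula (\ref{green}) gives
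$$\Phi(T,a,b)-\Phi(T,a,0)-\Phi(T,0,b)=2I(\psi_{a,0},\psi_{0,b})=-2\la a,Y(T)^{-1}b\ra .$$
Thus $Y$ and $\dot Y$ are definable on $(0,\infty)$. The equation has constant coefficients, so $Yu+\dot Yv$ is a solution for all $u,v\in V$. Its Cauchy data $(v,u+Bv)$ are arbitrary, so every solution has this form.
\endproof

\subsection{A Quantitative Goh Condition}
Suppose that $\overline\M\cap\Pos=\{0\}$. Since $\M$ and $\Pos$ are cones, compactness gives a constant $\kappa$ such that
\begin{equation}\label{coercive}
|M|\le\kappa\,{\rm dist}(M,\Pos)\qquad\text{for all }M\in\M .
\end{equation}
The next estimate does not bound $\lambda$. It says that, if $\lambda$ is large, the curve stays close to a translate of the subspace on which $v\mapsto M_v$ is small.

\begin{prop}\label{apriori}
Assume (\ref{coercive}). Let $x$ be a normal extremal with $I\ge0$ on $H^1_0([t_1,t_2],V)$. Let $J$ be the middle half of $[t_1,t_2]$, and let $\bar x$ be the mean of $x$ on $J$. Then
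\begin{equation}\label{bound}
\int_J\big(|B_{x(t)}|^2+|M_{x(t)-\bar x}|^2\big)\,dt\le A,
\end{equation}
where $A$ depends only on $k$, $\kappa$ and $\ell=t_2-t_1$.
\end{prop}
\proof For $t_1<s<t<t_2$, integration of (\ref{ric}) gives
\begin{equation}\label{chord}
M_{x(t)-x(s)}^\top=R(t)-R(s)+\int_s^tR^\top R\,d\tau .
\end{equation}
The integral belongs to $\Pos$, and $M_{x(t)-x(s)}$ belongs to $\M$. By (\ref{coercive}),
\begin{equation}\label{chord2}
|M_{x(t)-x(s)}|\le\kappa\big(|R(s)|+|R(t)|\big).
\end{equation}
Taking the trace of (\ref{chord}), we obtain
$$\int_s^t|R|^2d\tau\le\kappa_1\big(|R(s)|+|R(t)|\big),\qquad \kappa_1=\sqrt k\,(\kappa+1).$$
Let $m$ be the midpoint of the interval, and put $h(\sigma)=\int_{m-\sigma}^{m+\sigma}|R|^2$ for $0<\sigma<\ell/2$. Then $h^2\le2\kappa_1^2h'$. If $h(\ell/4)>0$, we integrate $(-1/h)'\ge1/(2\kappa_1^2)$ over $[\ell/4,\ell/2)$. In either case
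$$\int_J|R|^2dt=h(\ell/4)\le8\kappa_1^2/\ell .$$
Now $|B_x|\le2|R|$ by (\ref{ric}). Averaging (\ref{chord2}) over $s\in J$ bounds $|M_{x(t)-\bar x}|$ by $\kappa$ times the sum of $|R(t)|$ and the mean of $|R|$ on $J$. This proves (\ref{bound}).
\endproof

\subsection{The Reduction to Subgroups}
Consider a set of maps from $[0,1]$ to a finite-dimensional vector space. We call it \emph{compactly parametrized} (c.p.) if each member has the form $f(\theta,\cdot)$ with $\theta\in\Theta$, for one compact set $\Theta\subset\R^N$ and one map $f$ that is real-analytic near $\Theta\times[0,1]$. We may always enlarge $\Theta$ to a finite union of closed cubes. Bounded sets of constants are c.p. Finite unions, sums, products and derivatives of c.p.\ sets are c.p. Every c.p.\ set is uniformly bounded.

\begin{lemma}\label{cp}
{\rm(1)} Let $\mathcal F$ be a set of solutions on $[0,1]$ of equations $\ddot h=\Pi(t,h,\dot h)$, where $\Pi$ is a polynomial in $(h,\dot h)$ of bounded degree whose coefficients range in a c.p.\ set. If $\mathcal F$ is bounded in $C^1$, then it is c.p.

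{\rm(2)} If $\mathcal F$ is c.p., then so is $\{h/\|h\|_\infty:h\in\mathcal F,\ h\ne0\}$. Moreover, for each nondegenerate interval $J\subset[0,1]$ there is a constant $C$ such that
$$\|h\|_\infty\le C\sup_{s,t\in J}\Big|\int_s^th\,d\tau\Big|\qquad\text{for all }h\in\mathcal F .$$
\end{lemma}
\proof (1) Take as parameters those of the coefficients, together with $h(0)$ and $\dot h(0)$. Let $\Theta$ be the closure of the set of values that occur. By the Arzel\`a--Ascoli theorem the solution exists on $[0,1]$ for every parameter in $\Theta$. By analytic dependence on parameters it is analytic near $\Theta\times[0,1]$.

(2) By compactness it suffices to work near one point $\theta_0\in\Theta$. The map $f$ is holomorphic and bounded on the product of a polydisc $D$ about $\theta_0$ and the interior of an ellipse with foci $0$ and $1$. Expand it in the Chebyshev polynomials $\tau_m$ of $[0,1]$:
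$$f(\theta,t)=\sum_mf_m(\theta)\tau_m(t).$$
Then $\sup_D|f_m|\le C\varrho^{-m}$ for some $\varrho>1$. For real $\theta$ we also have $|f_m(\theta)|\le2\|f(\theta,\cdot)\|_\infty$. The ring of germs at $\theta_0$ is Noetherian, so finitely many components $c_1,\dots,c_l$ of the $f_m$ generate the ideal of all of them.

We use Cartan's division theorem \cite[Chapter II, Section D]{GR}. It gives a smaller polydisc $D'$ such that every bounded holomorphic $g$ on $D$ with germ in this ideal equals $\sum c_ig_i$ on $D'$, with $\sup_{D'}|g_i|\le C\sup_D|g|$. Applying this to the components of each $f_m$ and summing over $m$, we get
$$f(\theta,t)=\sum_{i=1}^lc_i(\theta)G_i(\theta,t),$$
with $G_i$ analytic near $\{\theta_0\}\times[0,1]$. Taking real parts, we may assume that the $G_i$ are real. After division by $\|f(\theta,\cdot)\|_\infty$, the coefficients $c_i(\theta)$ lie in $[-2,2]$. We take them as new parameters, which proves the first claim.

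The normalized set is relatively compact in $C^0$. Its limit points are analytic and have norm 1, so none of them vanishes identically on $J$. The inequality follows by compactness.
\endproof

\begin{prop}\label{reduction}
Fix $A>0$ and a nondegenerate compact interval $J\subset[0,1]$. Consider all normal extremals $x:[0,1]\to V$, with arbitrary multipliers, that satisfy $x(0)=0$, $|\dot x|\le1$ and (\ref{bound}). This set of curves is c.p.
\end{prop}
\proof We write $\lesssim$ for inequalities whose constants do not depend on $x$ or on the multiplier. A function attached to $x$ is called c.p.\ if it ranges in a c.p.\ set as $x$ and the multiplier vary.

(1) \emph{A chain of subgroups.} Since $|\bar x|\le1$, we may replace $x$ by $x-\bar x$ and $B_0$ by $B_{\bar x}$. Equations (\ref{identities}) and (\ref{normal}) are preserved. Now $B_0$ is the mean of $B_x$ on $J$, so $|B_0|\lesssim1$. Choose an orthonormal basis $e_1,\dots,e_k$ of $V$ such that
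$$\int_J\la x,e_i\ra\la x,e_j\ra\,dt=a_i^2\delta_{ij},\qquad a_1\ge\dots\ge a_k\ge0 .$$
Then $a_1\lesssim1$, and $\sum a_i^2|M_{e_i}|^2=\int_J|M_x|^2dt\le A$. Therefore
\begin{equation}\label{scales}
a_j|M_{e_i}|\lesssim1\qquad\text{for }i\le j .
\end{equation}

Let $P_j$ be the orthogonal projection onto $W_j={\rm span}\{e_1,\dots,e_j\}$, with $W_0=0$. Fix $t_0\in J$, and let $\gamma_j$ be the curve in $W_j$ defined by
$$\ddot\gamma_j=P_jB_{\gamma_j}\dot\gamma_j,\qquad \gamma_j(t_0)=P_jx(t_0),\qquad \dot\gamma_j(t_0)=P_j\dot x(t_0).$$
This is a normal extremal of the Carnot subgroup generated by $W_j$. It has constant speed, so it exists on $[0,1]$. We have $\gamma_0=0$ and $\gamma_k=x$. We prove by induction on $j=1,\dots,k$ that
\begin{equation}\label{claim}
\gamma_j-\gamma_{j-1}=a_jh_j,\quad\text{where $h_j$ is c.p.\ and takes values in $W_j$.}
\end{equation}
Summing over $j$ then proves the proposition.

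Let $0\le j<k$, and suppose that (\ref{claim}) holds up to $j$. Then $\gamma_j$ is c.p., and by (\ref{scales}) so is
$$M_{\gamma_j}=\sum_{i\le m\le j}\la h_m,e_i\ra\,a_mM_{e_i}.$$
Hence $M_{\dot\gamma_j}$ and $B_{\gamma_j}$ are c.p., and so is the error
$$g=B_{\gamma_j}\dot\gamma_j-\ddot\gamma_j=({\rm Id}-P_j)B_{\gamma_j}\dot\gamma_j .$$

(2) \emph{The error has size $a_{j+1}$.} Put $w=x-\gamma_j$. By (\ref{identities}),
\begin{equation}\label{w}
\ddot w=B_x\dot w+M_{\dot\gamma_j}^\top w+g .
\end{equation}
Split $w=u+v$ with $u=P_jw$ and $v=({\rm Id}-P_j)x$. Then $\|v\|_{L^2(J)}\lesssim a_{j+1}$. Let $\sigma=\|v\|_{C^1(J)}$.

We have $P_jg=0$ and $u(t_0)=\dot u(t_0)=0$, while $\|B_x\|_{L^2(J)}\lesssim1$. Gronwall's inequality, applied to the projection of (\ref{w}) onto $W_j$, gives $\|u\|_{C^1(J)}\lesssim\sigma$. Thus $\|w\|_{C^1(J)}\lesssim\sigma$.

Integrating (\ref{w}) gives $|\int_s^tg|\lesssim\sigma$ for $s,t\in J$. By Lemma \ref{cp}(2), $\|g\|_\infty\lesssim\sigma$ on all of $[0,1]$. Equation (\ref{w}) now gives $\|\ddot v\|_{L^2(J)}\lesssim\sigma$. We insert this in the interpolation inequality
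$$\|v\|_{C^1(J)}\le\eta\|\ddot v\|_{L^2(J)}+C_\eta\|v\|_{L^2(J)}$$
with a small fixed $\eta$, and obtain $\sigma\lesssim a_{j+1}$. Consequently
\begin{equation}\label{small}
|w(t_0)|+|\dot w(t_0)|+\|g\|_\infty\lesssim a_{j+1}.
\end{equation}
By Lemma \ref{cp}(2) again, $g=a_{j+1}\tilde g$ with $\tilde g$ c.p.

(3) \emph{The next subgroup.} The curve $z=\gamma_{j+1}-\gamma_j$ lies in $W_{j+1}$ and satisfies
$$\ddot z=P_{j+1}\big(B_{\gamma_{j+1}}\dot z+M_{\dot\gamma_j}^\top z+g\big).$$
Its Cauchy data at $t_0$ are the projections of those of $w$. We have no bound on $B_{\gamma_{j+1}}$ yet, but this matrix is skew, so it drops out of $\la\dot z,\ddot z\ra$. Hence
$$\Big|\frac{d}{dt}\big(|z|^2+|\dot z|^2\big)\Big|\lesssim|z|^2+|\dot z|^2+|g|^2 .$$
By (\ref{small}), $\|z\|_{C^1[0,1]}\lesssim a_{j+1}$. If $a_{j+1}=0$ we take $h_{j+1}=0$. Otherwise $h=z/a_{j+1}$ is bounded in $C^1$ and solves
$$\ddot h=P_{j+1}\Big(B_{\gamma_j}\dot h+\sum_{i\le j+1}\la h,e_i\ra\,a_{j+1}\big(M_{e_i}^\top-M_{e_i}\big)\dot h+M_{\dot\gamma_j}^\top h+\tilde g\Big).$$
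By (\ref{scales}) all coefficients of this equation are c.p. Lemma \ref{cp}(1) shows that $h_{j+1}=h$ is c.p., which completes the induction.
\endproof

\section{Subriemannian Spheres of Step 3}

The first two theorems hold in Carnot groups of any step $r\ge3$. Their hypotheses do not involve the inner product.

\begin{theorem}[Subanalyticity: Necessity]\label{exp}
If $\M\cap\Pos\ne\{0\}$, then the exponential function is definable from $S$. In particular $S$ is not subanalytic.
\end{theorem}
\proof Let $M=M_{\lambda,y}\in\Pos$ be nonzero, and take $\mu=0$. Since $M$ is symmetric, (\ref{gohline}) holds. The index form $\int(|\dot\psi|^2+\la\psi,M\psi\ra)$ is nonnegative. If $Mv=m^2v$ with $m>0$ and $v\neq0$, then $e^{mt}v$ is a Jacobi field. By Proposition \ref{transfer} it is definable on $(0,\infty)$. Hence $\exp$ is definable, and $S$ cannot belong to $\R_{an}$.
\endproof

\begin{theorem}[Failure of Tameness]\label{wild}
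Suppose that some $M\in\M\cap\Pos$ satisfies $[\ker M,V^1]\ne V^2$. Then the sine function and the set $\mathbb Z$ are definable from $S$. In particular $S$ belongs to no o-minimal structure.
\end{theorem}
\proof Write $M=M_{\lambda,y}$, and choose $\mu\ne0$ that annihilates $[\ker M,V^1]$. Since $M$ is symmetric and $y\in\ker M$, condition (\ref{gohline}) holds. The skew operator $B=B_0$ is nonzero because $[V^1,V^1]=V^2$. It vanishes on $\ker M$, so it preserves $N=(\ker M)^\perp$. On $N$ the form $M$ is positive definite.

Extend the inner product to a Hermitian one. For $\xi\in\R$ and unit vectors $v\in N\otimes\mathbb C$, consider the real number
$$F(\xi,v)=\frac{-\xi\la v,iBv\ra}{\xi^2+\la v,Mv\ra}.$$
The function $F$ is continuous, odd in $\xi$ and not identically zero. It tends to zero uniformly as $|\xi|\to\infty$. So it attains a positive maximum at some $(\xi_0,v_0)$ with $\xi_0\ne0$. After multiplying $\mu$ by a positive constant, we may assume that the maximum is 1. Then the Hermitian matrices
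$$H(\xi)=\xi^2\,{\rm Id}+i\xi B+M$$
are positive semidefinite on $V\otimes\mathbb C$ for all $\xi$. Also $\la v_0,H(\xi_0)v_0\ra=0$, and therefore $H(\xi_0)v_0=0$.

Extend $\psi\in H^1_0([0,T],V)$ by zero. Plancherel's formula gives
$$I(\psi)=\frac1{2\pi}\int_\R\la\hat\psi(\xi),H(\xi)\hat\psi(\xi)\ra\,d\xi\ge0 ,$$
so Proposition \ref{transfer} applies. The relation $H(\xi_0)v_0=0$ says that ${\rm Re}(e^{i\xi_0t}v_0)$ is a Jacobi field. It is therefore definable on $(0,\infty)$. One of its components is $c\sin(\xi_0t+\varphi)$ with $c\ne0$. Hence the sine function is definable, and so is its zero set $\pi\mathbb Z$.
\endproof

\begin{coro}\label{free}
{\rm(1)} If $Q$ is semidefinite of rank at least 2, the sphere of $\G_Q$ belongs to no o-minimal structure. This gives examples of step 3 and dimension 7.

{\rm(2)} The same holds for every free Carnot group of rank $k\ge3$ and step at least 3.

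{\rm(3)} Let $\triangle$ be a bracket-generating distribution of rank $k\ge3$, with any metric. Let $p$ be a point near which the growth vector is constant and $\dim\triangle^3=k(k+1)(2k+1)/6$, where $\triangle^3$ is spanned by the brackets of length at most 3. Then, in any chart, the distance from $p$ is not definable in an o-minimal structure on any neighbourhood of $p$.
\end{coro}
\proof (1) By Example \ref{ex}, one of $\pm Q$ lies in $\M\cap\Pos$. Its kernel has codimension at least 2 in $V^1$. Hence $\ker M\wedge V^1\ne\Lambda^2V^1$, and Theorem \ref{wild} applies.

(2) The free algebra maps onto the algebra of $\G_Q$, with $Q$ positive definite on $\R^{k-1}$. The map is an isomorphism on the first two layers. Pulling back $\lambda$ gives the same form $M$, so Theorem \ref{wild} applies again.

(3) We use the following facts from \cite{Be}. A polynomial change of variables turns the chart into privileged coordinates at $p$. In these coordinates the rescaled distances $\epsilon^{-1}d(p,\delta_\epsilon q)$ converge to the distance of the tangent Carnot group. The exponential coordinates of that group are polynomial in $q$. So the sphere of the tangent group is definable from the germ of $d(p,\cdot)$. The dimension hypothesis says that its first three layers are those of the free algebra, and the proof of (2) applies.
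\endproof

The hypothesis of (3) holds for generic germs of rank $k$ in dimension at least $k(k+1)(2k+1)/6$. We now turn to the converse of Theorem \ref{exp}.

\begin{theorem}[Subanalyticity: Sufficiency]\label{sub}
Let $\G$ have step at most 3, and suppose that $\overline\M\cap\Pos=\{0\}$. Then the closed unit ball and the unit sphere are subanalytic.
\end{theorem}
\proof (1) Let $d(q)\le1$ and $\epsilon>0$. The mapping (\ref{end}) is weakly continuous on bounded sets of $H^1$. So the functional
$$\int_0^1|\dot x|^2dt+\epsilon^{-1}|\E(x)-q|^2,\qquad x(0)=0,$$
has a minimizer $x_{q,\epsilon}$; here we use any Euclidean norm for which the layers are orthogonal. Comparison with a shortest curve to $q$ gives
$$\int_0^1|\dot x_{q,\epsilon}|^2dt\le1,\qquad |\E(x_{q,\epsilon})-q|^2\le\epsilon .$$
Let $(\mu,\lambda)$ be the components of $\epsilon^{-1}(\E(x_{q,\epsilon})-q)$ in the second and third layers. The first variation shows that $x_{q,\epsilon}$ is a normal extremal with this multiplier. Its speed is constant, so it is at most 1. The second variation gives
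$$I(\phi)+\epsilon^{-1}|{\rm d}\E(\phi)|^2\ge0\qquad\text{for }\phi\in H^1_0 .$$
Thus $I\ge0$ on a subspace of $H^1_0$ of codimension at most $n$.

(2) Divide $[0,1]$ into $n+1$ equal intervals. If each of them supported some $\phi\in H^1_0$ with $I(\phi)<0$, then $I$ would be negative definite on a space of dimension $n+1$, contrary to (1). So Proposition \ref{apriori} applies on one of these intervals, with a constant $A$ independent of $q$ and $\epsilon$. By Proposition \ref{reduction}, applied to the $n+1$ middle halves, the set of all curves $x_{q,\epsilon}$ is c.p.

(3) Let $f(\theta,\cdot)$, $\theta\in\Theta$, be a parametrization of this set, with $\Theta$ a finite union of closed cubes. Subtracting $f(\theta,0)$, we may assume that every curve starts at $0$. The end-point and the energy of $f(\theta,\cdot)$ are analytic in $\theta$. Hence
$$K=\Big\{\E(f(\theta,\cdot)):\ \theta\in\Theta,\ \int_0^1|\partial_tf(\theta,t)|^2dt\le1\Big\}$$
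is compact and subanalytic. It lies in the closed unit ball. It contains every point $\E(x_{q,\epsilon})$, and so, letting $\epsilon\to0$, every $q$ with $d(q)\le1$. Thus $K$ is the closed unit ball, and its boundary $S$ is subanalytic too.
\endproof

\begin{coro}\label{iff}
Let $\G$ have step 3, and suppose that $\M$ is closed. This holds if $\dim V^3=1$, and also if $[V^1,[V^1,y]]=V^3$ for every nonzero $y\in V^1$. Then the following are equivalent:

{\rm(1)} $S$ is subanalytic;

{\rm(2)} the exponential function is not definable from $S$;

{\rm(3)} no Legendre form $M_{\lambda,y}$ is symmetric, positive semidefinite and nonzero.

\noindent In particular, subanalyticity does not depend on the inner product.
\end{coro}
\proof Polynomial growth in $\R_{an}$ gives (1)$\Rightarrow$(2). Theorem \ref{exp} gives (2)$\Rightarrow$(3), and Theorem \ref{sub} gives (3)$\Rightarrow$(1). If $\dim V^3=1$, then $\M$ is a linear space. Under the other hypothesis $M_{\lambda,y}\ne0$ for all unit $\lambda$ and $y$. Then $\M$ is the cone over a compact set that avoids $0$, so it is closed.
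\endproof

\begin{remark}
The groups $\G_Q$ illustrate all three theorems. If $Q$ is indefinite, the sphere is subanalytic. This includes degenerate $Q$, for which the lines in $\ker Q$ are minimizers satisfying both the Goh and the Legendre condition. If $Q$ has rank 1, the sphere is not subanalytic. If $Q$ is semidefinite of rank at least 2, the sphere defines the integers.

Two questions remain. We do not know which groups of step 3 have subanalytic spheres when $\M\cap\Pos=\{0\}$ and $\overline\M\cap\Pos\ne\{0\}$. Nor do we know whether a sphere of step 3 lies in an o-minimal structure whenever the hypothesis of Theorem \ref{wild} fails.
\end{remark}

\end{document}
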